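\documentclass[12pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\id}{{\rm id}}
\renewcommand{\Im}{{\rm Im}\,}

\title{Non-density of periodic points for automorphisms of projective K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
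We construct automorphisms of positive entropy of projective K3 surfaces with non-empty Fatou set. This answers a question of Cantat and McMullen. The examples are defined over real number fields, they act minimally on the real locus, and their periodic points are confined to a closed set of arbitrarily small volume. Hyperk\"ahler examples of every even dimension follow. The proof uses an identity between rotation numbers and periods, which allows us to locate surfaces with complex multiplication among those given by a small divisor argument.
\end{abstract}

\noindent
{\bf Classification AMS 2010:} 37F, 32H50, 14J28, 14J50.

\section{Introduction}

Let $f$ be a holomorphic automorphism of a complex projective surface $X$. Denote by $d$ the spectral radius of $f^*$ on $H^2(X,\R)$. By theorems of Gromov and Yomdin, the topological entropy of $f$ is $\log d$. We are interested in the case $d>1$. The {\it Fatou set} of $f$ is the largest open set on which the family $(f^n)_{n\in\Z}$ is locally equicontinuous. Our model for the dynamics on this set is the translation $\tau_\theta(\zeta):=\zeta+\theta$, with $\theta\in\R^2$, on the tube
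$$A_s:=\big\{\zeta\in\C^2/\Z^2,\ |\Im\zeta_1|<s,\ |\Im\zeta_2|<s\big\},$$
which is a product of two annuli.

\begin{definition}\rm
Assume that $1,\theta_1,\theta_2$ are linearly independent over $\Q$. An open set $U\subset X$ is a {\it Herman domain} of period $m$ and rotation vector $\theta$ if $U,f(U),\ldots,f^{m-1}(U)$ are disjoint and there is a biholomorphic map $\iota:A_s\to U$, for some $s>0$, such that $f^m\circ\iota=\iota\circ\tau_\theta$.
\end{definition}

Such a domain lies in the Fatou set and contains no periodic point.

Let us recall some known facts, see \cite{Cantat01,Cantat14}. If $\omega$ is a K\"ahler form, the Green currents
$$T_\pm:=\lim_{n\to\infty}d^{-n}(f^{\pm n})^*(\omega)$$
exist and have continuous local potentials. Up to a multiplicative constant, $\mu:=T_+\wedge T_-$ is the unique probability measure of maximal entropy, and the saddle points of period $n$ are equidistributed with respect to $\mu$ as $n\to\infty$. This theorem of Cantat has its origin in the work of Bedford-Lyubich-Smillie on H\'enon maps \cite{BLS}, which Dinh and Sibony extended to H\'enon-type automorphisms in every dimension \cite{DS}. Recently, Luo and Zhou treated automorphisms of compact K\"ahler manifolds with simple action on cohomology \cite{LZ}, and de Th\'elin, Dinh and Kaufmann obtained a rate of convergence for H\'enon maps \cite{DDK}.

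So the law of distribution of periodic points is known in great generality. Much less is known about the set that these points occupy. They are dense for hyperbolic linear maps on tori and for the associated maps on Kummer surfaces. On the other hand, $T_\pm$ and $\mu$ vanish on the Fatou set, and Siegel discs exist on some rational surfaces and on some {\it non-projective} K3 surfaces \cite{BK,McM02,McM07}. On a projective K3 surface, $f$ multiplies the holomorphic 2-form $\Omega$ by a root of unity. This forces a resonance at every periodic point and excludes Siegel discs \cite{McM02}.

Is the Fatou set always empty on a projective K3 surface? Are the periodic points dense, and does $\mu$ have full support? Is the invariant probability measure $\vol$, proportional to $\Omega\wedge\overline\Omega$, ergodic? These questions go back to Cantat and McMullen \cite{Cantat01,McM02}, see also \cite{Cantat14,CantatICM,Tosatti}.

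In this paper, we show that all these properties can fail for the most classical example. A smooth surface $X$ of degree $(2,2,2)$ in $\P^1\times\P^1\times\P^1$ is a K3 surface. Its three projections to $\P^1\times\P^1$ have degree 2 and define three involutions $\sigma_1,\sigma_2,\sigma_3$. Following \cite{Mazur,Cantat01,McM02}, we consider
$$f:=\sigma_3\circ\sigma_2\circ\sigma_1.$$
A vector $\theta\in\R^2$ is {\it Diophantine} if there are $\gamma,\nu>0$ such that ${\rm dist}(n\cdot\theta,\Z)\geq\gamma|n|^{-\nu}$ for all $n\in\Z^2\setminus\{0\}$. By taking norms, one sees that this holds when $1,\theta_1,\theta_2$ is a basis of a real cubic field.

\begin{theorem}\label{th_main}
Let $\theta\in\R^2$ be a Diophantine vector and let $0<\epsilon<1$. There is a smooth real surface $X$ of degree $(2,2,2)$ such that $f$ has topological entropy $\log(9+4\sqrt5)$ and the following properties hold.
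\begin{enumerate}
\item The map $f$ has a Herman domain $U$ of period $2$ and rotation vector $\theta$.
\item We have $\vol(U\cup f(U))>1-\epsilon$.
\item The real locus $X(\R)$ consists of two tori, one in $U$ and one in $f(U)$, and every orbit of $f$ in $X(\R)$ is dense in $X(\R)$.
\end{enumerate}
If $1,\theta_1,\theta_2$ is a basis of a totally real cubic field, e.g. if $\theta_j=2\cos(2\pi j/7)$, then $X$ and $f$ can be chosen defined over a real number field.
\end{theorem}

In particular, the periodic points and the supports of $T_\pm$ and $\mu$ lie in a closed set of volume smaller than $\epsilon$. The measure $\vol$ is not ergodic, since the smaller tubes in $U$ are invariant under $f^2$. The real map has zero entropy and no periodic point. Here is a consequence in higher dimension.

\begin{corollary}\label{cor_main}
For all $m\geq1$ and $0<\epsilon<1$, there is an automorphism of positive entropy of a projective hyperk\"ahler manifold of dimension $2m$, defined over a number field, whose Fatou set contains an open set of normalized volume larger than $1-\epsilon$ without periodic points.
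\end{corollary}

The closest earlier results that we know are the following. Moncet constructed {\it birational} maps of $\P^1\times\P^1$, with dynamical degree larger than 1, whose real locus lies in the Fatou set \cite{Moncet2}. The idea of perturbing a translation and applying the theorem of Arnold and Moser comes from that work. He also used degenerations of $(2,2,2)$ surfaces to make the real entropy arbitrarily small \cite{Moncet1}. Filip and Tosatti found canonical currents without full support on projective K3 surfaces \cite{FT}. Their method uses iterated commutators and does not produce the Green current of a single automorphism.

We describe now our strategy. Consider a surface of the form
$$zP_+(x,y)+z^{-1}P_-(x,y)=R$$
with $R$ large. Over the region where $P_\pm$ are close to 1, it has two sheets, which are exchanged by $\sigma_3$. In logarithmic coordinates, $\sigma_1$ and $\sigma_2$ are close to reflections on each sheet. The point is that the centers of these reflections can be made to depend on the sheet. Then $f^2$ is close to a translation whose vector is a free parameter. After adjusting this parameter, we can conjugate $f^2$ to $\tau_\theta$. The smallness condition in this step does not depend on the length of the tube, and this gives the estimate on the volume.

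To reach number fields, we have to overcome a difficulty which is already visible for the circle maps $x\mapsto x+a+b\sin(2\pi x)$ with $b$ small. The parameters with a given Diophantine rotation number form an analytic curve, and the union of these curves is nowhere dense. There is no reason for such a curve to meet a prescribed countable set. In the same way, the above construction gives a submanifold of codimension 2 in the space of real surfaces, with no evident algebraic point.

We will show that rotation numbers are ratios of periods of $\Omega$. So this submanifold is defined by two {\it linear} equations in the period domain, with coefficients in $\Q(\theta_1,\theta_2)$. For a totally real cubic field, the arithmetic of quadratic forms provides a dense set of solutions corresponding to surfaces with complex multiplication. Such surfaces are defined over number fields.

\section{Preliminary on K3 surfaces and periods}\label{section_K3}

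This section collects the properties of $(2,2,2)$ surfaces that we need. Only Proposition \ref{prop_flux} concerns rotations. General facts on K3 surfaces can be found in \cite{Huybrechts}.

\medskip\noindent
{\bf Surfaces of degree $(2,2,2)$.}
Let $(x,y,z)$ be the coordinates of $Y:=\P^1\times\P^1\times\P^1$. We identify $H^0(Y,\Oc(2,2,2))$ with the space $\Vc\simeq\C^{27}$ spanned by the monomials $x^iy^jz^l$ with $i,j,l\in\{-1,0,1\}$. For $\Phi\in\Vc$, denote by $X_\Phi\subset Y$ its zero divisor. When $X=X_\Phi$ is smooth, it is a K3 surface and $\Omega$ is a multiple of the residue of $dx\wedge dy\wedge dz/(xyz\Phi)$.

Let $\pi_i$ be the projection of $Y$ which forgets the $i$-th coordinate. The birational involution $\sigma_i$ of $X$ associated with $\pi_i$ is an automorphism because $X$ is minimal. Its quotient is rational, so $\sigma_i^*\Omega=-\Omega$. Hence $f^2$ preserves $\Omega$.

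Let $h_i\in H^2(X,\Q)$ be the pull-back of the class of a point in the $i$-th factor. We have $h_i^2=0$ and $\langle h_i,h_j\rangle=2$ for $i\neq j$. These classes span a rational subspace $N$ of signature $(1,2)$. Its orthogonal complement $\Lambda$ has signature $(2,17)$.

\begin{lemma}\label{lemma_entropy}
If $X$ contains no fiber of $\pi_1,\pi_2,\pi_3$, then $d=9+4\sqrt5$. This condition is open in $\Phi$ and it holds when $X$ has Picard number $3$.
\end{lemma}
\proof
The projections are finite on $X$, so $\id+\sigma_i^*=\pi_i^*(\pi_i)_*$ on $H^2(X,\Q)$. It follows that $\sigma_1^*=-\id$ on $\Lambda$, that $\sigma_1^*$ fixes $h_2,h_3$ and that $\sigma_1^*h_1=-h_1+2h_2+2h_3$. Similar formulas hold for $\sigma_2,\sigma_3$. A direct computation shows that the characteristic polynomial of $f^*$ on $N$ is $(t+1)(t^2-18t+1)$. This gives the value of $d$.

The openness is clear. A fiber of $\pi_1$ contained in $X$ has self-intersection $-2$ and intersection numbers $1,0,0$ with $h_1,h_2,h_3$. The only class in $N$ with these intersection numbers is $(-h_1+h_2+h_3)/4$, whose square is $-1/4$. So the class of the fiber is not in $N$. The other projections are treated in the same way.
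\endproof

\noindent
{\bf Real surfaces and the period map.}
We endow $Y$ with the real structure
$$\rho(x,y,z):=(1/\overline x,1/\overline y,\overline z).$$
It becomes the standard one after a Cayley transform in $x$ and in $y$. Let $\Vc_\R$ be the space of $\Phi$ such that $\Phi\circ\rho=\overline\Phi$. It is a real form of $\Vc$.

Consider a ball $B\subset\Vc_\R$ such that, for $\Phi\in B$, the surface $X_\Phi$ is smooth and its real locus consists of two tori. Over $B$, the family is differentiably trivial together with $\rho$. So we can identify the cohomology groups of its members, and choose continuously an oriented component $\T$ of the real locus.

The involution $\rho^*$ is an isometry of $H^2(X,\Q)$ which is equal to $-\id$ on $N$. Denote by $\Lambda^\pm$ its eigenspaces in $\Lambda$. The Lefschetz formula gives $2+{\rm trace}(\rho^*|H^2)=\chi(X(\R))=0$. Hence $\dim\Lambda^+=10$ and $\dim\Lambda^-=9$.

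If $\Omega$ is chosen with $\rho^*\Omega=\overline\Omega$, it restricts to a real area form on $\T$. We normalize it by $\int_\T\Omega=1$. Its class is then $u+iv$ with $u\in\Lambda^+_\R$, $v\in\Lambda^-_\R$ and $u^2=v^2>0$. It follows that
$$\Lambda^+\text{ has signature }(1,9)\quad\text{and}\quad\Lambda^-\text{ has signature }(1,8).$$
Let $e_0\in\Lambda^+$ be the class dual to $\T$. The {\it period map} $\Pc(\Phi):=(u,v)$ is real analytic on $B$ and takes values in the $17$-dimensional manifold
$$\Dc:=\big\{(u,v)\in\Lambda^+_\R\times\Lambda^-_\R,\ u^2=v^2>0,\ \langle u,e_0\rangle=1\big\}.$$

\begin{proposition}\label{prop_period}
The map $\Pc:B\to\Dc$ is a submersion.
\end{proposition}
\proof
Since $H^1(Y,\Oc)=0$, the space $\Vc$ maps onto the space of sections of the normal bundle of $X$. So the cokernel of the Kodaira-Spencer map $\Vc\to H^1(X,T_X)\simeq\C^{20}$ embeds in $H^1(X,T_Y|_X)$. Since $H^1(Y,T_Y)=0$, the last group embeds in $H^2(Y,T_Y\otimes K_Y)$, which is dual to $H^1(Y,\Omega_Y^1)\simeq\C^3$. The Kodaira-Spencer map has therefore rank at least 17. By the local Torelli theorem, the same holds for the differential of the complex period map. As $\Vc_\R$ spans $\Vc$ over $\C$, the real rank of the differential of $\Pc$ is at least 17.
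\endproof

\noindent
{\bf Rotation numbers are periods.}
The following computation is a version of the flux of a symplectic diffeomorphism, see \cite{Banyaga}.

\begin{proposition}\label{prop_flux}
Let $g$ be an automorphism of a K3 surface $X$ with $g^*\Omega=\Omega$. Let $\iota:A_s\to X$ be a holomorphic embedding such that $g\circ\iota=\iota\circ\tau_\theta$, where $1,\theta_1,\theta_2$ are linearly independent over $\Q$. Set $\gamma_0:=\iota(\R^2/\Z^2)$. Then there are classes $\gamma_1,\gamma_2\in H_2(X,\Z)$ such that
$$\int_{\gamma_0}\Omega\neq0\qquad\text{and}\qquad\int_{\gamma_j}\Omega=\theta_j\int_{\gamma_0}\Omega\quad\text{for }j=1,2.$$
\end{proposition}
\proof
The form $\iota^*\Omega$ is holomorphic, nowhere zero and invariant under $\tau_\theta$. This translation is minimal on $\R^2/\Z^2$. So $\iota^*\Omega=C\,d\zeta_1\wedge d\zeta_2$ for a constant $C\neq0$, which is the integral of $\Omega$ on $\gamma_0$.

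Since $X$ is simply connected, the loop $\beta:=\iota(\{0\}\times\R/\Z)$ bounds a smooth 2-chain $\Sigma$. The loop $g(\beta)$ is $\iota(\{\theta_1\}\times\R/\Z)$. Let $\Sigma'$ be the chain given by the map $\iota$ on the oriented cylinder $[0,\theta_1]\times\R/\Z$. Its boundary is $g(\beta)-\beta$. Hence $\gamma_1:=\Sigma'-g(\Sigma)+\Sigma$ is a cycle. As $g$ preserves $\Omega$, the integral of $\Omega$ on $\gamma_1$ is equal to its integral on $\Sigma'$, that is, to $\theta_1C$. We obtain $\gamma_2$ by exchanging the two coordinates and the orientation.
\endproof

\section{Rotations on long tubes}\label{section_KAM}

In this section, $\theta$ is a fixed Diophantine vector and $\tau:=\tau_\theta$. We prove the theorem of Arnold and Moser on perturbations of $\tau$ \cite{Arnold,Moser}, following the usual Newton scheme. The proof is included because we need constants which do not depend on the length of the tube.

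We use the maximum norm on $\C^2$ and the associated operator norm. For a map $w$ on $A_s$, denote by $\|w\|_s$ the supremum of its norm and by $[w]$ its average on $\R^2/\Z^2$. We call $w$ {\it real} if $w(\overline\zeta)=\overline{w(\zeta)}$.

\begin{proposition}\label{prop_KAM}
There are constants $\epsilon_0,C_0>0$, depending only on $\theta$, with the following property. Let $s\geq1$ and let $\varphi:A_{s+1}\to\C^2$ be holomorphic with $\|\varphi\|_{s+1}\leq\epsilon_0$. Then there are a vector $\kappa(\varphi)\in\C^2$, with $|\kappa(\varphi)|\leq C_0\|\varphi\|_{s+1}$, and a holomorphic embedding $H:A_s\to A_{s+1}$ such that $H(A_s)\supset A_{s-1/4}$ and
$$H+\theta+\kappa(\varphi)+\varphi\circ H=H\circ\tau.$$
If $\varphi$ is real, so are $\kappa(\varphi)$ and $H$. If $\varphi$ depends holomorphically on parameters, so does $\kappa(\varphi)$.
\end{proposition}

\begin{lemma}\label{lemma_difference}
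Let $w$ be holomorphic and bounded on $A_s$, with $s\geq 1$ and $[w]=0$. There is a unique holomorphic $\psi$ on $A_s$ such that $[\psi]=0$ and $\psi\circ\tau-\psi=w$. For $0<\delta<1$, we have $\|\psi\|_{s-\delta}\leq c\,\delta^{-\nu-2}\|w\|_s$, where $c$ depends only on $\theta$.
\end{lemma}
\proof
The Fourier coefficients of $w$ satisfy $|w_n|\leq\|w\|_se^{-2\pi s(|n_1|+|n_2|)}$. Those of $\psi$ must be $w_n/(e^{2\pi in\cdot\theta}-1)$ for $n\neq0$. On $A_{s-\delta}$, the resulting series is bounded by a constant times
$$\|w\|_s\sum_{n\neq0}|n|^\nu e^{-2\pi\delta(|n_1|+|n_2|)}.$$
The last sum does not involve $s$ and is $O(\delta^{-\nu-2})$.
\endproof

\noindent
{\bf End of the proof of Proposition \ref{prop_KAM}.}
Put $s_n:=s+2^{-n-1}$. We construct by induction vectors $\kappa_n$ and maps $H_n=\id+\eta_n$ on $A_{s_n}$, with $\|\eta_n\|_{s_n}\leq1/8$ and $\|D\eta_n\|_{s_n}\leq1/8$. We start with $\kappa_0=0$ and $\eta_0=0$. The error at step $n$ is
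$$E_n:=\kappa_n+\varphi\circ H_n+\eta_n-\eta_n\circ\tau,\qquad r_n:=\|E_n\|_{s_n}.$$
In particular, $r_0\leq\|\varphi\|_{s+1}$.

The matrix $Q:=(DH_n\circ\tau)^{-1}$ is within $1/7$ of the identity. So $[Q]$ is invertible and we can define $\kappa':=-[Q]^{-1}[QE_n]$. Lemma \ref{lemma_difference} gives a solution of
$$\psi\circ\tau-\psi=Q(E_n+\kappa').$$
Set $\eta':=DH_n\cdot\psi$, $\eta_{n+1}:=\eta_n+\eta'$ and $\kappa_{n+1}:=\kappa_n+\kappa'$. Differentiating the definition of $E_n$ gives
$$(D\varphi\circ H_n)\eta'+\eta'=DE_n\cdot\psi+(DH_n\circ\tau)\psi.$$
Since $\eta'\circ\tau=(DH_n\circ\tau)(\psi\circ\tau)$, we deduce that
$$E_{n+1}=DE_n\cdot\psi+\big(\varphi\circ(H_n+\eta')-\varphi\circ H_n-(D\varphi\circ H_n)\eta'\big).$$
As long as $\eta_n$ and $\eta_{n+1}$ are bounded by $1/8$, the map $\varphi$ is only evaluated in $A_{s+3/4}$. Its second derivatives are bounded there by an absolute constant, if $\epsilon_0\leq1$. Apply the lemma and Cauchy's inequalities with $\delta=2^{-n-3}$. We get a constant $C\geq1$, depending only on $\theta$, such that
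$$|\kappa'|+\|\eta'\|_{s_{n+1}}+\|D\eta'\|_{s_{n+1}}\leq C^{n+1}r_n\qquad\text{and}\qquad r_{n+1}\leq C^{n+1}r_n^2.$$

Take $\epsilon_0:=1/(16C^2)$. By induction, $r_n\leq(2C)^{-n}r_0$ and the corrections at step $n$ are bounded by $2^{-n}Cr_0$. Their sum is at most $2Cr_0\leq1/8$, so the construction can be continued indefinitely. The limits $\kappa(\varphi)$ and $H=\id+\eta$ satisfy the required identity, with $C_0:=2C$.

We have $\|\eta\|_s\leq 1/8$ and $\|D\eta\|_s\leq1/8$. So the lift of $H$ to the convex tube in $\C^2$ is injective. It commutes with $\Z^2$, hence $H$ is an embedding. For $\zeta'\in A_{s-1/4}$, the map $\zeta\mapsto\zeta'-\eta(\zeta)$ is a contraction of the closed ball of center $\zeta'$ and radius $1/8$. This shows that $\zeta'\in H(A_s)$. Finally, each step preserves reality and holomorphic dependence on parameters, and the convergence is uniform.
\hfill$\square$

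\section{Herman domains of large volume}\label{section_Herman}

We prove in this section the analytic part of the main theorem. It is important for the next section that we obtain a whole submanifold of examples.

\begin{proposition}\label{prop_family}
Let $\theta$ be Diophantine and let $0<\epsilon<1$. There is a non-empty real analytic submanifold $M$ of codimension $2$ in $\Vc_\R$ such that, for every $\Phi\in M$, the surface $X_\Phi$ is smooth and satisfies Properties {\rm 1, 2, 3} of Theorem \ref{th_main}. Moreover, the map $\iota:A_s\to U$ sends $\R^2/\Z^2$ onto the component of $X_\Phi(\R)$ on which $|z|>1$.
\end{proposition}

We identify $\C^2/\Z^2$ with $\C^*\times\C^*$ by $x=e^{2\pi i\zeta_1}$ and $y=e^{2\pi i\zeta_2}$. Then $\rho$ acts by $\zeta\mapsto\overline\zeta$. Let $R\geq10$ and $\ell\geq10$ be large numbers and put $t:=e^{-2\pi\ell}$. For $\alpha\in\C^2$ with $|\alpha-\theta|\leq1/10$, define $a_j:=e^{\pi i\alpha_j}$ and
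$$p(x):=(1+tx)\Big(1+\frac tx\Big),\qquad q_j(x):=\Big(1+\frac{2tx}{a_j}\Big)\Big(1+\frac{2ta_j}{x}\Big).$$
Our model is
$$\Phi_\alpha:=z\,p(x)p(y)+z^{-1}q_1(x)q_2(y)-R.$$
It belongs to $\Vc_\R$ when $\alpha$ is real.

On $\overline A_{\ell-1}$, we have $|tx^{\pm1}|<1/500$ and $|ty^{\pm1}|<1/500$. Since $1/2\leq|a_j|\leq2$, the four factors $p(x),p(y),q_1(x),q_2(y)$ are within $1/60$ of 1. So over this set, the surface $X_{\Phi_\alpha}$ consists of an {\it upper sheet}, where $|z|>R/2$, and a {\it lower sheet}, where $|z|<2/R$. The same holds for $\Phi_\alpha+\Psi$ when $\Psi\in\Vc$ is small enough. We use $\zeta$ as a coordinate on both sheets.

\begin{lemma}\label{lemma_translation}
There is an absolute constant $C_1$ with the following property. Let $R$ be larger than an absolute constant and let $\Psi$ belong to a ball of center $0$ in $\Vc$, small enough in terms of $R$ and $\ell$. Then, for the surface defined by $\Phi_\alpha+\Psi$, the map $f$ sends the upper sheet over $A_{\ell-2}$ into the lower sheet, the map $f^2$ sends it into the upper sheet, and
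$$f^2(\zeta)=\zeta+\alpha+\varphi_{\alpha,\Psi}(\zeta)\qquad\text{with}\quad\|\varphi_{\alpha,\Psi}\|_{\ell-2}\leq C_1R^{-2}.$$
The map $\varphi_{\alpha,\Psi}$ is holomorphic in $(\zeta,\alpha,\Psi)$. It is real when $\alpha$ and $\Psi$ are real.
\end{lemma}
\proof
Assume first that $\Psi=0$. The product of the two roots in $x$ is the ratio of the coefficients of $x^{-1}$ and $x$ in $\Phi_\alpha$. So $\sigma_1$ fixes $y,z$ and is given by
$$x\mapsto\frac1x\cdot\frac{z^2p(y)+2a_1q_2(y)}{z^2p(y)+2a_1^{-1}q_2(y)}.$$
The last factor is $1+O(R^{-2})$ on the upper sheet and $a_1^2(1+O(R^{-2}))$ on the lower one, with absolute constants. A similar formula holds for $\sigma_2$. Thus, up to $O(R^{-2})$, the involution $\sigma_j$ for $j=1,2$ acts by
$$\zeta_j\mapsto-\zeta_j\quad\text{on the upper sheet},\qquad\zeta_j\mapsto\alpha_j-\zeta_j\quad\text{on the lower sheet}.$$
It fixes $z$, so it preserves each sheet as long as we stay over $A_{\ell-1}$. The involution $\sigma_3$ fixes $\zeta$ and exchanges the sheets.

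Start from a point of the upper sheet over $\zeta\in\overline A_{\ell-2}$. Since $|\Im\alpha_j|\leq1/10$, its successive images under the six involutions composing $f^2$ stay over $A_{\ell-1}$. Its image by $f$ lies in the lower sheet over $-\zeta+O(R^{-2})$. Its image by $f^2$ lies in the upper sheet over $\zeta+\alpha+O(R^{-2})$.

The numerators and denominators above do not vanish on the compact set under consideration. So the estimate persists for small $\Psi$, with a larger constant, and the dependence on $(\zeta,\alpha,\Psi)$ is holomorphic. For real parameters, $\rho$ commutes with $f$ and preserves each sheet. This gives the last assertion.
\endproof

\begin{lemma}\label{lemma_volume}
Fix $R\geq10$. For $\ell$ large enough and $\alpha$ real, the surface $X_{\Phi_\alpha}$ is smooth. The part of it which does not lie over $A_{\ell-4}$ has measure $O(1/\ell)$ for $\vol$, uniformly in $\alpha$.
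\end{lemma}
\proof
Define $\chi_c(w):=(1+w)(1+2cw)$. For $|c|=1$, this polynomial has two simple roots. Its critical value $-(1-2c)^2/(8c)$ has modulus at most $9/8$. The discriminant of $\Phi_\alpha$ with respect to $z$ is
$$\Delta=R^2-4P_1(x)P_2(y)\qquad\text{with}\quad P_j(x):=p(x)q_j(x)=\chi_{1/a_j}(tx)\,\chi_{a_j}(t/x).$$
The surface is smooth if the associated curve of degree $(4,4)$ in $\P^1\times\P^1$ is smooth. The form $\Omega$ is then a constant times $\Delta^{-1/2}d\zeta_1\wedge d\zeta_2$. So the volume of the part lying over a set $S$ is proportional to the integral $I(S)$ of $|\Delta|^{-1}$ on $S$, for the Lebesgue measure in $\zeta$.

We cut the first factor $\P^1$ into the annulus $\{|\Im\zeta_1|<\ell-4\}$ and two closed discs $\{|w|\leq e^{8\pi}\}$, where $w=1/(tx)$ or $w=x/t$. We do the same for the second factor. On the annulus, $|P_j-1|\leq1/20$. On each disc, the Lebesgue measure in $\zeta_j$ is a constant times $|w|^{-2}$ times the Lebesgue measure in $w$. Moreover, on any bounded set of values of $w$,
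$$w^2P_j=(w+1)(w+2c)+O(t^2)\qquad\text{for some }c\text{ with }|c|=1.$$

We will use the following elementary fact. Let $\mathcal F$ be a compact family of holomorphic functions on a neighbourhood of a compact set $K$. Assume that no member vanishes together with its differential. Then the same is true on $K$ for the functions $G$ close enough to $\mathcal F$, and the integrals of $|G|^{-1}$ on $K$ are bounded. There are three cases.

\medskip\noindent
{\it Product of the two annuli.} We have $R^2/2\leq|\Delta|\leq2R^2$. So the curve does not meet this set and $I(A_{\ell-4})$ is comparable to $\ell^2$.

\medskip\noindent
{\it Product of a disc and an annulus.} Fix a point of the annulus and let $b$ be the value there of the corresponding function $P_j$. Then $w^2\Delta$ is within $O(t^2)$ of
$$R^2w^2-4b(w+1)(w+2c),\qquad|b-1|\leq1/20,\quad|c|=1.$$
This polynomial does not vanish at 0. Its roots are simple because $R^2/(4b)$ is not the critical value of $\chi_c$. So the curve is smooth in this region and the integral in $w$ is bounded. The contribution to $I$ is $O(\ell)$.

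\medskip\noindent
{\it Product of two discs.} With coordinates $w,w'$, the function $w^2w'^2\Delta$ is within $O(t^2)$ of
$$R^2w^2w'^2-4(w+1)(w+2c)(w'+1)(w'+2c'),\qquad|c|=|c'|=1.$$
On $\{w=0\}$ and on $\{w'=0\}$, this polynomial has simple roots. At a singular point of its zero set with $ww'\neq0$, the number $R^2/4$ would be the product of the critical values of $\chi_c$ and $\chi_{c'}$. This is impossible since $R\geq10$. So the curve is smooth in this region and the contribution to $I$ is $O(1)$.

\medskip
The lemma follows by comparing the three cases.
\endproof

\noindent
{\bf End of the proof of Proposition \ref{prop_family}.}
Choose $R$ so large that Lemma \ref{lemma_translation} applies and $C_1R^{-2}\leq\min(\epsilon_0,10^{-3}/C_0)$. Then choose $\ell$ so large that Lemma \ref{lemma_volume} applies and the measure estimated there is smaller than $\epsilon$. Finally, take $\Psi$ in the ball given by Lemma \ref{lemma_translation} and put $s:=\ell-3$.

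By Proposition \ref{prop_KAM}, the vector $\kappa(\varphi_{\alpha,\Psi})$ is holomorphic in $(\alpha,\Psi)$ and has norm at most $10^{-3}$. By Cauchy's inequalities,
$$\alpha\mapsto\theta+\kappa(\varphi_{\alpha,\Psi})$$
is a contraction of $\{|\alpha-\theta|\leq1/20\}$ into itself. Its fixed point $\alpha(\Psi)$ is holomorphic in $\Psi$. It is real for $\Psi\in\Vc_\R$, since it is the limit of the iterates of $\theta$.

Assume from now on that $\Psi$ is real and define $\Phi:=\Phi_{\alpha(\Psi)}+\Psi$. For $\Psi=0$, the surface $X_\Phi$ is smooth and its part over $A_{\ell-4}$ has measure larger than $1-\epsilon$. By continuity, both properties persist for $\Psi$ small enough.

On the upper sheet, $f^2$ is the map $\zeta\mapsto\zeta+\theta+\kappa(\varphi)+\varphi(\zeta)$ with $\varphi:=\varphi_{\alpha(\Psi),\Psi}$. Let $\iota$ be the lift to this sheet of the embedding $H$ given by Proposition \ref{prop_KAM}, and let $U:=\iota(A_s)$. We have $f^2\circ\iota=\iota\circ\tau_\theta$, and $f(U)$ lies in the lower sheet. This is Property 1.

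The set $U$ contains the upper sheet over $A_{\ell-4}$. Since $f$ and $\sigma_3$ preserve $\vol$, the number $\vol(U\cup f(U))=2\,\vol(U)$ is at least the measure of the two sheets over $A_{\ell-4}$. This is Property 2.

The real locus lies over $\R^2/\Z^2$ and $\rho$ preserves each sheet. So $X_\Phi(\R)$ consists of the two tori over $\R^2/\Z^2$, which are exchanged by $f$. As $H$ is real, $\iota$ maps $\R^2/\Z^2$ onto the upper torus. Property 3 follows from the minimality of $\tau_\theta$.

Finally, the differential of $\Psi\mapsto\Phi_{\alpha(\Psi)}+\Psi$ at $0$ is the sum of the identity and an operator of rank at most 2. So the image of this map contains a real analytic submanifold $M$ of dimension 25 in $\Vc_\R\simeq\R^{27}$.
\hfill$\square$

\section{Non-density of periodic points over number fields}\label{section_CM}

Let $M$ be as in Proposition \ref{prop_family}. After shrinking it, we can assume that it is contained in a ball $B$ as in Section \ref{section_K3}. We take for $\T$ the component of the real locus on which $|z|>1$. Put $\theta_0:=1$. The first step is to describe $M$ in terms of periods.

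\begin{proposition}\label{prop_linear}
After replacing $M$ by a non-empty open subset, the following holds. There are $e_1,e_2\in\Lambda^+$ such that $e_0,e_1,e_2$ are linearly independent and $\Pc(M)$ is an open subset of
$$\Dc_\theta:=\big\{(u,v)\in\Dc,\ \langle u,e_j\rangle=\theta_j\text{ for }j=0,1,2\big\}.$$
Moreover, $f$ has entropy $\log(9+4\sqrt5)$ for every $\Phi\in M$.
\end{proposition}
\proof
Let $\Phi\in M$ and $(u,v)=\Pc(\Phi)$. Apply Proposition \ref{prop_flux} to $g=f^2$, take real parts and project the classes dual to $\gamma_1,\gamma_2$ onto $\Lambda^+$. Up to a change of sign, we obtain $e_1,e_2\in\Lambda^+$ with $\langle u,e_j\rangle=\theta_j$. There are only countably many pairs $(e_1,e_2)$ and each one defines a closed condition on $\Phi$. By Baire's theorem, we can shrink $M$ so that the same pair works for all $\Phi\in M$.

The classes $e_0,e_1,e_2$ are linearly independent because $\theta_0,\theta_1,\theta_2$ are linearly independent over $\Q$. So $\Dc_\theta$ is a submanifold of codimension 2 in $\Dc$. By Proposition \ref{prop_period}, $\Pc^{-1}(\Dc_\theta)$ is a submanifold of codimension 2 in $B$. It contains $M$, which has the same dimension. Hence $M$ is open in it and $\Pc(M)$ is open in $\Dc_\theta$.

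Consider a non-zero rational class $b=b^++b^-$ with $b^\pm\in\Lambda^\pm$. It is of type $(1,1)$ exactly when $\langle u,b^+\rangle=\langle v,b^-\rangle=0$. We check that this closed condition has empty interior in $\Dc_\theta$. This is clear if $b^-\neq0$. Otherwise, if it held on an open set, the function $\langle\cdot,b^+\rangle$ would vanish on the affine space
$$\mathcal A:=\big\{u\in\Lambda^+_\R,\ \langle u,e_j\rangle=\theta_j\text{ for }j=0,1,2\big\}.$$
We would get $b^+=\sum r_je_j$ with $r_j\in\Q$ and $\sum r_j\theta_j=0$, hence $b=0$.

By Baire's theorem again, some surface in $M$ has Picard number 3. We conclude by Lemma \ref{lemma_entropy}, after shrinking $M$ once more.
\endproof

Assume now that $\theta_0,\theta_1,\theta_2$ is a basis of a totally real cubic field $F\subset\R$.

Recall that the {\it transcendental part} of $H^2(X,\Q)$ is the smallest rational subspace whose complexification contains the class of $\Omega$. A projective K3 surface has {\it complex multiplication} if a CM field acts on this space by endomorphisms of Hodge structure and makes it a vector space of dimension 1. Piatetski-Shapiro and Shafarevich proved that such a surface is defined over a number field, see \cite{PS,Rizov}.

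\begin{proposition}\label{prop_CM}
Every non-empty open subset of $\Dc_\theta$ contains a point $(u,v)$ such that any surface $X_\Phi$ with $\Pc(\Phi)=(u,v)$ has complex multiplication by $F(i)$.
\end{proposition}

Trace forms are the usual tool for constructing such Hodge structures, see \cite{PS,Taelman}. Here, we also have to satisfy the equations of $\Dc_\theta$.

Let $\xi\in F$ be positive, with its two other conjugates negative. Denote by $F_\xi$ the space $F$ with the rational bilinear form $\Tr(ab/\xi)$, where $\Tr$ is the trace from $F$ to $\Q$. It has signature $(1,2)$. Let $w_\xi\in F_\xi\otimes\R$ be the vector such that $\langle w_\xi,a\rangle=a$ for all $a\in F$. By diagonalizing the form with the three real embeddings of $F$, we see that $w_\xi^2=\xi$.

If $V$ is a rational quadratic space, we call a vector of $V_\R$ {\it $\xi$-special} when it is the image of $w_\xi$ under a rational isometric embedding $F_\xi\to V$.

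\begin{lemma}\label{lemma_CM}
If $\Pc(\Phi)=(u,v)$, where $u\in\Lambda^+_\R$ and $v\in\Lambda^-_\R$ are $\xi$-special, then $X_\Phi$ has complex multiplication by $F(i)$.
\end{lemma}
\proof
The two embeddings give a subspace $W=F_\xi\oplus F_\xi$ of $\Lambda$ whose complexification contains $\omega:=u+iv$. Identify $W$ with $F(i)$ by $(a,b)\mapsto a+ib$. Then $\langle\omega,k\rangle=k$ for $k\in W$. As this map is injective, $W$ is the transcendental part.

The bilinear form on $W$ is $\Tr({\rm Re}(k\overline{k'})/\xi)$. So the multiplication by $k$ is adjoint to the multiplication by $\overline k$. It follows that $\omega$ and $\overline\omega$ are eigenvectors of all these multiplications, and that their orthogonal complement is invariant. Hence the CM field $F(i)$ acts on $W$ by endomorphisms of Hodge structure.
\endproof

\begin{lemma}\label{lemma_reflection}
Let $V$ be a rational quadratic space of signature $(1,n)$ and let $V'$ be a rational subspace. Let $u_0,\widetilde u\in V_\R$ be such that $u_0^2=\xi$, the vector $\widetilde u$ is $\xi$-special and $u_0-\widetilde u\in V'_\R$. Then $u_0$ is a limit of $\xi$-special vectors in $u_0+V'_\R$.
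\end{lemma}
\proof
We can assume that $w:=u_0-\widetilde u\neq0$. We have $w^2=2(\xi-\langle u_0,\widetilde u\rangle)$, which is not zero by the equality case of the reverse Cauchy-Schwarz inequality. The reflection associated with $w$ sends $\widetilde u$ to $u_0$. Approximate $w$ by vectors of $V'$. The associated reflections are rational isometries, so they send $\widetilde u$ to $\xi$-special vectors. These vectors lie in $\widetilde u+V'_\R=u_0+V'_\R$ and converge to $u_0$.
\endproof

\noindent
{\bf End of the proof of Proposition \ref{prop_CM}.}
Let $\Oc$ be the given open set. The affine space $\mathcal A$ has dimension 7. So we can choose $(u,v)\in\Oc$ with $u$ outside the span of $e_0,e_1,e_2$. Put $r:=u^2$.

The three vectors $e_j-\theta_ju/r$ are linearly independent and lie in the negative definite space $u^\perp\subset\Lambda^+_\R$. So their Gram matrix
$$\big(\langle e_i,e_j\rangle-\theta_i\theta_j/r\big)_{0\leq i,j\leq2}$$
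is negative definite. Moreover, the differential at $u$ of the quadratic form restricted to $\mathcal A$ is not zero. Hence, for every $\xi$ close enough to $r$, there is $(u_0,v_0)\in\Oc$ with $u_0^2=v_0^2=\xi$. Indeed, it is enough to move $u$ in $\mathcal A$ and to rescale $v$.

The field $F$ is dense in $\R^3$ via its three embeddings. Choose $\xi\in F$ close to $r$, whose two other conjugates are negative and very large in absolute value. Then the rational matrix
$$G:=\big(\langle e_i,e_j\rangle-\Tr(\theta_i\theta_j/\xi)\big)_{0\leq i,j\leq2}$$
is close to the previous one, and is therefore negative definite. Consider the rational quadratic space
$$W:=F_\xi\oplus(\Q^3,G),$$
which has signature $(1,5)$. If $\varepsilon_0,\varepsilon_1,\varepsilon_2$ is the standard basis of $\Q^3$, the vectors $(\theta_j,\varepsilon_j)$ are linearly independent and have the same Gram matrix as the $e_j$.

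By the Hasse-Minkowski theorem, a non-degenerate rational form of rank at least 4 represents every non-zero rational number that it represents over $\R$, see \cite[Ch.~IV]{Serre}. Diagonalize $W$ and apply this statement to one basis vector at a time. Since $\Lambda^+$ has signature $(1,9)$, we obtain an isometric embedding $W\to\Lambda^+$. By Witt's extension theorem, we can assume that it sends $(\theta_j,\varepsilon_j)$ to $e_j$. The image $\widetilde u$ of $w_\xi$ is then $\xi$-special and satisfies $\langle\widetilde u,e_j\rangle=\theta_j$. In the same way, $F_\xi$ embeds in $\Lambda^-$, so $\Lambda^-_\R$ contains a $\xi$-special vector.

Apply Lemma \ref{lemma_reflection} to $u_0$, with $V=\Lambda^+$ and $V'=\{e_0,e_1,e_2\}^\perp$. Apply it also to $v_0$, with $V=V'=\Lambda^-$. We get $\xi$-special vectors $u_1\in\mathcal A$ and $v_1\in\Lambda^-_\R$, as close as we wish to $u_0$ and $v_0$. Since $u_1^2=v_1^2=\xi$, the point $(u_1,v_1)$ belongs to $\Oc$. Lemma \ref{lemma_CM} gives the result.
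\hfill$\square$

\medskip\noindent
{\bf End of the proof of Theorem \ref{th_main}.}
For a general Diophantine vector, any $\Phi\in M$ works, by Propositions \ref{prop_family} and \ref{prop_linear}. In the cubic case, Proposition \ref{prop_CM} applied to $\Pc(M)$ gives $\Phi\in M$ such that $X:=X_\Phi$ has complex multiplication. So $X$ is obtained by extension of scalars from a K3 surface over $\overline\Q$. It remains to find an equation which is both algebraic and real.

The Picard group of a K3 surface does not change under extension of algebraically closed fields. So the three line bundles of classes $h_j$ are defined over $\overline\Q$. Each of them has exactly two independent sections, because $\Oc_Y(-1,-2,-2)$ has no cohomology. These sections give the embedding of $X$ in $Y$. Therefore, the orbit $O$ of $\Phi$ under ${\rm GL}_2(\C)^3$ contains a polynomial with algebraic coefficients.

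Use coordinates in which $\rho$ is the standard conjugation. The orbit $O$ is a smooth locally closed subvariety of $\Vc$, defined over $\overline\Q$ and stable under conjugation. It is thus defined over the real closed field $\overline\Q\cap\R$, and its points over this field are dense in $O(\R)$. The orbit of $\Phi$ under ${\rm GL}_2(\R)^3$ has the same dimension as $O(\R)$, so it is open in $O(\R)$. Hence, after a real change of coordinates in each factor, the equation of $X$ has real algebraic coefficients. The involutions $\sigma_j$ are defined over the field generated by these coefficients.
\hfill$\square$

\medskip\noindent
{\bf Proof of Corollary \ref{cor_main}.}
Apply Theorem \ref{th_main} in the cubic case, with $\epsilon/m$ instead of $\epsilon$. The Hilbert scheme $X^{[m]}$ of $m$ points on $X$ is a projective hyperk\"ahler manifold of dimension $2m$ \cite{Beauville}. The map $f$ induces an automorphism of $X^{[m]}$, defined over a number field, whose entropy is $m\log(9+4\sqrt5)$, see \cite{Oguiso}.

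Consider the invariant open set of subschemes made of $m$ distinct points of $U\cup f(U)$. On reduced subschemes, the invariant volume is induced by the product measure on $X^m$. So this open set has normalized volume $\vol(U\cup f(U))^m>1-\epsilon$. The map $f$ is an isometry for a flat metric on $U\cup f(U)$ and has no periodic point there. It follows that our open set lies in the Fatou set and contains no periodic point.
\hfill$\square$

\begin{remark}\rm
The surfaces over number fields obtained above have Picard number 16, since their transcendental part has dimension 6. The proof gives neither an explicit equation nor a bound on the degree of the field of definition. Over $\R$, the proof of Proposition \ref{prop_linear} gives examples of Picard number 3.
\end{remark}

\begin{remark}\rm
Herman domains are exceptional in the {\it complex} family of $(2,2,2)$ surfaces. Every automorphism of a projective K3 surface has an iterate preserving $\Omega$. So by Proposition \ref{prop_flux}, a Herman domain forces some ratio of two integral periods to be real and irrational. Such a ratio is locally a meromorphic function of $\Phi$, and it is non-constant unless it is a rational constant. Hence, for Lebesgue almost every $\Phi\in\Vc$, no automorphism of $X_\Phi$ has a Herman domain. This argument says nothing about Fatou components in which the orbit closures are circles. We do not know whether the Fatou set is empty for almost every $\Phi$.
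\end{remark}

\end{document}
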